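\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{enumitem}

\title{Cube Complexes and Covers of Large Systole}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{clm}{Claim}
\theoremstyle{definition}
\newtheorem{dff}[thm]{Definition}

\newcommand{\sys}{\mathrm{sys}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\backslash}

\begin{document}

\begin{abstract}
A closed hyperbolic $3$-manifold of volume $V$ has systole at most $(1+o(1))\log V$. We prove that every closed hyperbolic $3$-manifold, arithmetic or not, has finite covers of arbitrarily large volume $V$ and systole at least $(\frac12-o(1))\log V$.

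More generally, the Erd\H{o}s--Sachs girth bound holds for every cubulated hyperbolic group. If such a group acts geometrically with growth rate $h$, then it has a subgroup of index at most $e^{(h+o(1))L}$ and systole at least $L$. The proof combines random families of disjoint hyperplanes with a count of geodesics according to the repetitions in the words they carry.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%
\section{Introduction}

How many sheets does a cover need in order to have no short essential loops? Suppose that balls in the universal cover of a finite graph or a closed manifold grow at exponential rate $h>0$. A ball of radius less than half the systole embeds, so a cover of degree $N$ satisfies\footnote{We write $a\lesssim b$ for $a\leq(1+o(1))\,b$.}
\begin{equation}\label{eq_moore}
\sys\lesssim\frac{2}{h}\log N .
\end{equation}
For regular graphs this is the Moore bound on the girth. Erd\H{o}s and Sachs \cite{ES} showed that in every valence there are regular graphs that achieve half of it:
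\begin{equation}\label{eq_es}
\sys\gtrsim\frac{1}{h}\log N .
\end{equation}
In special valences, number theory replaces the numerator by $\frac43$ \cite{LPS}, and very recently by $\frac85$ (see \cite{Bad} and the references there).

For hyperbolic surfaces we have $h=1$, and congruence covers of arithmetic surfaces reach the constant $\frac43$ \cite{BS,KSV}. Petri and Walker \cite{PW} carried the Erd\H{o}s--Sachs argument over to surfaces and obtained the constant $1$ without congruences. After work of Katz and Sabourau \cite{KS} and of Liu and Petri \cite{LP}, Cai \cite{Cai} reached this constant in every large genus. Liu and Petri also showed that random regular covers of a prescribed closed surface achieve the constant $\frac13$.

In dimension three and higher, the explicit constants known to us all come from congruence covers of arithmetic manifolds. Katz, Schaps and Vishne \cite{KSV} obtained $\sys\gtrsim\frac23\log\vol$ for arithmetic $3$-manifolds. Murillo \cite{Mur} obtained $\sys\gtrsim\frac{8}{n(n+1)}\log\vol$ for arithmetic $n$-manifolds of simplest type, which differs from \eqref{eq_moore} by a factor of order $n$. For an arbitrary closed hyperbolic manifold, linearity of the fundamental group gives logarithmic growth \cite{BC}, with a constant that depends on the manifold. The combinatorial constructions do not apply, because they rest on the freedom to reglue single edges or curves.

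We prove that \eqref{eq_es} nevertheless holds for every hyperbolic group that acts properly and cocompactly on a CAT(0) cube complex (Theorem \ref{thm_main}). Lengths may be measured in any geodesic space on which the group acts geometrically. In particular, every closed hyperbolic $3$-manifold has a sequence of finite covers, with volumes tending to infinity, such that
\[
\sys\gtrsim\tfrac12\log\vol .
\]
Closed hyperbolic $n$-manifolds that are arithmetic of simplest type, or commensurable with a reflection orbifold, have covers with
\[
\sys\gtrsim\tfrac{1}{n-1}\log\vol
\]
(Corollary \ref{cor_main}). This improves on Murillo's constant for all $n\geq6$. Each of these bounds is within a factor $2$ of \eqref{eq_moore}.

A family of disjoint hyperplanes defines a homomorphism to a free group, and hence many random covers. One family cannot suffice, because it does not see the geodesics that avoid it. Our first step is to construct finitely many families such that \emph{every} long geodesic crosses \emph{almost all} of them (Proposition \ref{prp_families}). We then attach random matrices in $\SL_2(\F_q)$ to each family. The standard estimate for such matrices \cite{GHSSV,LP} would give one third of \eqref{eq_es}. To obtain the full constant, we show that a word can only be unusually likely to vanish if it is repetitive, and that few geodesics carry repetitive words (Proposition \ref{prp_count}). Random colorings of hyperplanes appear, for another purpose, in Agol's work \cite{Ago}. Trading repetition against probability is familiar from the theory of random groups \cite{Oll}.

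We do not close the factor $2$ between \eqref{eq_moore} and \eqref{eq_es}, and we do not improve the constants $\frac43$ and $\frac23$ for arithmetic surfaces and $3$-manifolds.

%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}

This section fixes notation and explains how hyperplanes turn paths into words.

\subsection{Cube complexes}
Call a group \emph{cubulated} if it acts properly and cocompactly on a CAT(0) cube complex. We rely on the following results of Agol and of Haglund and Wise.

\begin{thm}\cite{Ago,HW}\label{thm_special}
Let a hyperbolic group act properly and cocompactly on a CAT(0) cube complex $X$. Then it has a finite index subgroup $\Gamma$ with the following properties.
\begin{enumerate}[leftmargin=0.3in]
\item $\Gamma$ acts freely, no hyperplane crosses one of its $\Gamma$-translates, and the hyperplanes have $\Gamma$-invariant co-orientations.
\item $\Gamma$ embeds in a right-angled Artin group, and in $\GL_m(\Z)$ for some $m$.
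\item Every quasiconvex subgroup of $\Gamma$ is separable and is a retract of a finite index subgroup of $\Gamma$.
\end{enumerate}
\end{thm}

We fix such a pair $\Gamma,X$ with $\Gamma$ infinite. Paths are edge paths, and distances and geodesics refer to the graph metric $d$ on the vertices of $X$. The \emph{carrier} of a hyperplane is the set of endpoints of its dual edges. Distances to or between hyperplanes are those of their carriers.

We use the following standard facts. A geodesic crosses exactly the hyperplanes that separate its endpoints, once each. Carriers are convex, and the stabilizer of a hyperplane acts cocompactly on its carrier. Three vertices $x,y,z$ have a median $\mu$, which lies on the majority side of every hyperplane, and the Gromov product $(x|y)_z$ equals $d(z,\mu)$. Since $X$ is hyperbolic, there is an integer $\delta\geq1$ such that every geodesic from $x$ to $y$ passes within $\delta$ of $\mu$, and
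\begin{equation}\label{eq_hyp}
(x|y)_z\geq\min\{(x|w)_z,(w|y)_z\}-\delta\qquad\text{for all vertices }w,x,y,z.
\end{equation}

\subsection{The geometry of paths}
Let $\Gamma$ also act properly, cocompactly and isometrically on a proper geodesic space $Z$. For $z\in Z$ and a subgroup $\Lambda\leq\Gamma$, set
\[
h=\lim_{t\to\infty}\frac1t\log\#\{g\in\Gamma: d_Z(z,gz)\leq t\},\qquad
\sys(\Lambda\bs Z)=\inf_{y\in Z,\ g\in\Lambda\smallsetminus\{1\}}d_Z(y,gy).
\]
Choose an equivariant map $f$ from the vertices of $X$ to $Z$. It is a quasi-isometry. For a geodesic $\sigma$ from $x$ to $y$ we write $\ell(\sigma)=d_Z(f(x),f(y))$. By the Morse lemma there is a constant $A$ such that, whenever $\sigma$ is cut into intervals $\sigma_1,\dots,\sigma_n$,
\begin{equation}\label{eq_add}
\ell(\sigma)\leq\ell(\sigma_1)+\dots+\ell(\sigma_n)\leq\ell(\sigma)+An .
\end{equation}

A \emph{segment} in a cover of $\Gamma\bs X$ is a path that lifts to a geodesic. A \emph{closed geodesic} is a non-constant based closed path whose bi-infinite periodic lift is a geodesic. Both inherit $\ell$ from their lifts. By Haglund's theorem \cite{Hag}, an automorphism of $X$ that fixes no vertex, and no power of which swaps the sides of a hyperplane, translates along a geodesic. This applies to every $g\in\Gamma\smallsetminus\{1\}$. Using \eqref{eq_add} on many periods, we see that one period has $\ell\leq d_Z(z,gz)+A$ for all $z\in Z$. Therefore
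\begin{equation}\label{eq_sys}
\text{if $\Lambda\bs X$ has no closed geodesic with $\ell\leq L$, then }\sys(\Lambda\bs Z)\geq L-A .
\end{equation}

\subsection{Words from hyperplanes}
Let $\cW$ be a family of pairwise disjoint (that is, non-crossing) hyperplanes, invariant under a subgroup $\Lambda\leq\Gamma$. A path \emph{carries} a word in the alphabet $\Lambda\bs\cW$: we list the orbits of the members of $\cW$ that it crosses, with signs given by the co-orientations. The boundary of a square carries a freely trivial word, so we obtain a homomorphism
\[
\varphi:\Lambda\longrightarrow F(\Lambda\bs\cW)
\]
to the free group on this alphabet. Two vertices in the carrier of $H\in\cW$ that lie on the same side of $H$ are joined by a path carrying the empty word. In particular, $\varphi$ kills the stabilizer of $H$. The members of $\cW$ that separate two vertices are nested, so the word carried by a geodesic depends only on its endpoints.

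To make such words reduced, we need nearby hyperplanes to lie in different orbits. The next lemma is a simple case of quantitative separability (compare \cite{HP}).

\begin{lem}\label{lem_collar}
For every $r\geq1$ there is a normal subgroup $\Gamma(r)\leq\Gamma$ of index $e^{O(r)}$ such that distinct hyperplanes in one $\Gamma(r)$-orbit are more than $r$ apart.
\end{lem}

\begin{proof}
Let $H$ be a hyperplane. Its stabilizer $S$ is quasiconvex, so there is a retraction $\pi:\Gamma'\to S$ from a finite index subgroup. Using $\Gamma\leq\GL_m(\Z)$, set
\[
\Gamma'_n=\{g\in\Gamma': g\equiv\pi(g)\equiv1 \bmod n\}.
\]
Suppose that $g\in\Gamma'_n$ and $d(H,gH)\leq r$. By cocompactness there are $s_1,s_2\in S$ such that $u=s_1gs_2$ has word length $O(r)$ in $\Gamma'$. The entries of $u$ and $\pi(u)$ are then of size $e^{O(r)}$, and $u\equiv s_1s_2\equiv\pi(u)$ modulo $n$. For a suitable $n=e^{O(r)}$ this forces $u=\pi(u)\in S$, so $gH=H$.

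The group $\Gamma'_n$ has index $e^{O(r)}$ and at most $[\Gamma:\Gamma']$ conjugates. We let $\Gamma(r)$ be the intersection of these conjugates, as $H$ runs over representatives of the finitely many $\Gamma$-orbits of hyperplanes.
\end{proof}

%%%%%%%%%%%%%%%%%%%
\section{Families of disjoint hyperplanes}

We call the $\Gamma$-orbits of hyperplanes \emph{colors}, and write $c$ for their number. Each color is a family of disjoint hyperplanes, but a geodesic may avoid many colors. Here we construct families that mix the colors and that a given geodesic is unlikely to avoid.

\subsection{Sparse families}
We start by thinning out one color.

\begin{lem}\label{lem_sparse}
Let $r\geq1$ be an integer and let $p\in(0,1)$. There is an integer $R(r,p)\geq r$ with the following property. Each color $\cH$ has a random subfamily $\cA$, invariant under a fixed finite index subgroup, such that:
\begin{enumerate}[leftmargin=0.3in]
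\item distinct members of $\cA$ are more than $r$ apart;
\item each hyperplane belongs to $\cA$ with probability at most $p$;
\item if a geodesic has $R(r,p)$ edges, and any $r$ consecutive ones include an edge dual to $\cH$, then it crosses $\cA$ with probability at least $1-p$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Lambda=\Gamma(r)$ and consider $\varphi:\Lambda\to F=F(\Lambda\bs\cH)$. Choose $\Delta$ such that, for each $H\in\cH$, the hyperplanes within $r$ of $H$ form at most $\Delta$ orbits under the stabilizer of $H$ in $\Lambda$. Given $R$, choose a finite index normal subgroup $F'\leq F$ that contains no non-trivial element of length at most $R$, and put $\Lambda'=\varphi^{-1}(F')$.

Call two elements of $\Lambda'\bs\cH$ adjacent if they contain distinct hyperplanes at distance at most $r$. This graph has no loops. Its degrees are at most $\Delta$, whatever $R$ is, because $\Lambda'$ contains the $\Lambda$-stabilizer of every $H\in\cH$. Mark each orbit independently with probability $p$, and let $\cA$ be the union of the marked orbits that have no marked neighbor. Then (1) and (2) hold.

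Let a geodesic with $R$ edges be as in (3). It crosses members $H_1,\dots,H_n$ of $\cH$, with $n\geq\lfloor R/r\rfloor$. Consecutive ones lie in different $\Lambda$-orbits, so the word it carries is reduced. Suppose that $gH_a=H_b$ with $a<b$ and $g\in\Lambda'$. Then $b\geq a+2$. Let $x_a,x_b$ be the negative endpoints of the edges at which the geodesic crosses $H_a,H_b$. There is a path from $x_b$ to $gx_a$ that carries the empty word. So $\varphi(g)$ is conjugate to the word carried from $x_a$ to $x_b$. That word is non-empty, reduced and of length at most $R$, which contradicts $\varphi(g)\in F'$.

Thus the $H_a$ lie in $n$ different $\Lambda'$-orbits. Among these we can find at least $n/(\Delta^2+1)$ with disjoint closed neighborhoods in the graph. They belong to $\cA$ independently, each with probability at least $p(1-p)^\Delta$. This gives (3) when $R$ is large.
\end{proof}

\subsection{Mixing the colors}
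Given a family $\cA$ of hyperplanes, join two members if their carriers meet. A \emph{cluster} is the union of the carriers in one connected component of this graph. Put $Q=2c\delta$.

\begin{lem}\label{lem_cluster}
Suppose that every ball of radius $4Q$ meets the carriers of at most $c$ members of $\cA$. Then a geodesic with both endpoints in a cluster stays within $Q$ of that cluster.
\end{lem}

\begin{proof}
Fix a vertex $z$. Let $N_1,\dots,N_n$ be the carriers of distinct members of $\cA$, each meeting the next, and put $D=\min_j d(z,N_j)$. We prove by induction on $n$ that
\[
(x|y)_z\geq D-Q\qquad\text{for all }x\in N_1,\ y\in N_n .
\]
The lemma follows by taking $z$ on a geodesic from $x$ to $y$.

Call $N_j$ \emph{near} if $d(z,N_j)\leq D+Q$. Cut the sequence into pieces, which are the single near carriers and the maximal runs of other carriers. If $u$ lies in the first carrier of a piece and $v$ in the last, then $(u|v)_z\geq D$. For a near carrier this follows from convexity, and for a run it follows by induction. By \eqref{eq_hyp}, we still have $(u|v)_z\geq D-Q$ across any $2c+1$ or fewer consecutive pieces.

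Suppose that there are more than $c$ near carriers. In the first $c+1$ of them, choose vertices $p_0,\dots,p_c$ closest to $z$. Then
\[
d(p_0,p_j)=d(z,p_0)+d(z,p_j)-2(p_0|p_j)_z\leq2(D+Q)-2(D-Q)=4Q,
\]
contrary to the hypothesis. So the whole sequence has at most $2c+1$ pieces, which completes the induction.
\end{proof}

\begin{prp}\label{prp_families}
For every $\theta>0$ there are integers $R,k\geq1$, a finite index subgroup $\Gamma_1\leq\Gamma$, and $\Gamma_1$-invariant families $\cW_1,\dots,\cW_k$, each consisting of pairwise disjoint hyperplanes, such that every geodesic with $R$ edges crosses $\cW_i$ for at least $(1-\theta)k$ indices $i$.
\end{prp}

\begin{proof}
Let $\nu$ bound the number of hyperplanes within $Q$ of a vertex. Choose positive integers $n,s$ and a rational $p\in(0,1)$ such that
\[
(1-1/c)^n\leq\theta/3,\qquad c/s\leq\theta/3,\qquad \bigl(n+(n+1)\nu\bigr)p\leq\theta/3 .
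\]
Define scales $r_1=8Q$ and $r_{j+1}=nR(r_j,p)$, and let $R=r_{s+1}$.

We construct a random family $\cW$. Choose $j\in\{1,\dots,s\}$ uniformly. Apply Lemma \ref{lem_sparse} with $r=r_j$ to each color, and let $\cA$ be the union of the $c$ resulting families. Since $r_j\geq8Q$, Lemma \ref{lem_cluster} applies to $\cA$.

The clusters of $\cA$ are disjoint and are permuted by a finite index subgroup $\Lambda$. The stabilizer $S\leq\Lambda$ of a cluster $C$ therefore acts cocompactly on $C$. By Lemma \ref{lem_cluster} it is quasiconvex, and so it is separable. The elements $g\in\Lambda\smallsetminus S$ with $d(C,gC)\leq R$ form finitely many double cosets of $S$, so some finite index subgroup contains $S$ and none of these elements. Do this for one cluster in each $\Lambda$-orbit and intersect the normal cores. We obtain a finite index subgroup $\Lambda'\leq\Lambda$ for which distinct clusters at distance at most $R$ lie in different orbits.

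Give each $\Lambda'$-orbit of clusters a uniformly random color, independently. Let $\cW$ consist of the members of $\cA$ that have the color of their cluster. Crossing members of $\cA$ lie in one cluster and have different colors, so the members of $\cW$ are pairwise disjoint.

Now fix a geodesic $I_{s+1}$ with $R$ edges. For $t=s,\dots,1$, let $I_t$ be a subpath of $I_{t+1}$ with $r_t$ edges that crosses as few colors as possible. The number of colors drops fewer than $c$ times. So, with probability at least $1-\theta/3$, the paths $I_j$ and $I_{j+1}$ cross the same colors. In that case every subpath of $I_{j+1}$ with $r_j$ edges crosses all of these colors. Fix one of them, say $\cH$.

Cut $I_{j+1}$ into $n$ blocks of $R(r_j,p)$ edges. With conditional probability at least $1-\theta/3$, each block crosses a member of $\cA\cap\cH$ and no endpoint of a block is within $Q$ of $\cA$. By Lemma \ref{lem_cluster}, these $n$ hyperplanes then lie in different clusters, and hence in different $\Lambda'$-orbits of clusters. The probability that none of these orbits receives the color $\cH$ is at most $\theta/3$.

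So the geodesic crosses $\cW$ with probability at least $1-\theta$. The construction has finitely many outcomes, each of rational probability and each invariant under a finite index subgroup. We list them, with multiplicities proportional to their probabilities, as $\cW_1,\dots,\cW_k$.
\end{proof}

%%%%%%%%%%%%%%%%%%%
\section{Words carried by geodesics}

We now pass to a cover of small degree in which each short geodesic carries $k$ words, and we count geodesics by the repetitions in these words.

Fix a small $\eps>0$ with $1/\eps\in\Z$, and let $L$ be large in terms of $\eps$. Constants in $O(\cdot)$ depend only on $\Gamma,X,Z,f$. A quantity is \emph{bounded} if it has an upper bound that is independent of $L$ but may depend on $\eps$. Terms $o(L)$, and factors polynomial in $L$, may also depend on $\eps$. Set
\[
B=\eps^{-3},\qquad \rho=\eps^4L,\qquad \tau=\eps^8L,
\]
and take $R,k,\Gamma_1,\cW_1,\dots,\cW_k$ from Proposition \ref{prp_families} with $\theta=\eps^{10}$. These last objects do not depend on $L$. Fix an integer $n_0=O(L)$ such that every geodesic with $\ell\leq L$ has at most $n_0$ edges. We call a path \emph{short} if it has at most $n_0$ edges.

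\subsection{Basic properties}
Let $\Gamma_0=\Gamma_1\cap\Gamma(\rho)$ and $Y_0=\Gamma_0\bs X$. For large $L$, the complex $Y_0$ has $e^{O(\rho)}$ vertices. Put $P=\lceil e^{\eps L/k}\rceil$. For each $i$ and each $a\in\Gamma_0\bs\cW_i$, take a permutation $\pi_{i,a}$ of $\{1,\dots,P\}$, to be chosen in Lemma \ref{lem_good}. These permutations define a possibly disconnected cover $Y\to Y_0$ with fiber $\{1,\dots,P\}^k$. In it, crossing a member of $\cW_i$ in the orbit $a$ applies $\pi_{i,a}^{\pm1}$ to the $i$-th coordinate.

Let $G_i$ be the graph with vertices $1,\dots,P$ and an oriented edge from $s$ to $\pi_{i,a}(s)$ for each pair $(a,s)$. The $i$-th coordinate of a path $\sigma$ in $Y$ follows a path $w_i(\sigma)$ in $G_i$. We regard $w_i(\sigma)$ as a word whose \emph{letters} are the edges of $G_i$. Its entries correspond to the \emph{$i$-edges} of $\sigma$, that is, the edges dual to $\cW_i$. An \emph{occurrence} of a letter may have either sign.

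The \emph{type} of a segment or closed geodesic in $Y$ is its homotopy class relative to its endpoints. The type determines $\ell$ and all the words $w_i$.

\begin{dff}
An index $i$ is \emph{good} for a segment or closed geodesic $\sigma$ in $Y$ if:
\begin{itemize}[leftmargin=0.5in]
\item[(G1)] every subpath with at least $\tau$ edges contains an $i$-edge (for a closed geodesic, subpaths are taken in its periodic extension);
\item[(G2)] the subgraph of $G_i$ traced by $w_i(\sigma)$ has first Betti number at most $B$.
\end{itemize}
\end{dff}

An index that is good for $\sigma$ is good for all intervals in $\sigma$.

\begin{lem}\label{lem_good}
The permutations can be chosen so that every short closed geodesic in $Y$ has at least $(1-2\eps)k$ good indices.
\end{lem}

\begin{proof}
On a short closed geodesic, choose $O(\eps^{-8})$ vertices with consecutive ones at most $\tau/2$ edges apart. Consider the subpaths with $R$ edges that start at these vertices. Once $R\leq\tau/2$, every subpath with at least $\tau$ edges contains one of them, up to a period. So (G1) fails for at most $O(\eps^{-8})\theta k\leq\eps k$ indices.

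For (G2), choose the permutations uniformly and independently. We use the exposure argument of Broder and Shamir \cite{BrS}. Fix a short segment in $Y_0$ and an initial sheet, and reveal values of the permutations as the $k$ paths require them. A Betti number increases only when a newly revealed edge ends at a vertex that has already been visited. At each step this has conditional probability at most $(n_0+1)/(P-n_0)$. So the Betti numbers sum to $\eps Bk$ or more with probability at most
\[
\left(kn_0\,\frac{n_0+1}{P-n_0}\right)^{\eps Bk}=e^{-L/\eps+o(L)} .
\]
There are $e^{O(L)}$ choices for the homotopy class and the sheet. For small $\eps$, some choice of permutations therefore makes the sum less than $\eps Bk$ in all cases. Then (G2) fails for at most $\eps k$ indices.
\end{proof}

We fix such a choice from now on.

\begin{lem}\label{lem_basic}
Let $i$ be good for a short segment or short closed geodesic $\sigma$, and let $G$ be the graph traced by $w_i(\sigma)$.
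\begin{enumerate}[leftmargin=0.3in]
\item No letter occurs twice in a subpath with at most $\rho$ edges. Hence $w_i(\sigma)$ is reduced, and each letter occurs a bounded number of times. If $\sigma$ is a closed geodesic, then $w_i(\sigma)$ is non-empty and cyclically reduced.
\item Mark the vertices of $G$ of degree other than $2$, and any $t\geq1$ vertices besides. The degrees of the marked vertices sum to $O(B+t)$. They cut $G$ into $O(B+t)$ paths, which we call \emph{arcs}.
\item Consider the geodesics in $X$ that start at a given vertex, satisfy \emph{(G1)} for the index $i$, and carry a given word in the alphabet $\Gamma_0\bs\cW_i$. Their endpoints form a set of diameter $O(\tau)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from $\Gamma_0\leq\Gamma(\rho)$ and (G1). For (2), the graph $G$ has at most two vertices of degree $1$, because the word is reduced. Moreover, $\sum_v(\deg v-2)\leq2B-2$. So the degrees that are at least $3$ sum to at most $6B$.

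For (3), let $\alpha,\alpha'$ be two such geodesics starting at $o$. Suppose that the first $n$ members of $\cW_i$ that they cross are the same. Let $x,x'$ be the vertices just after the $n$-th crossing (both are $o$ if $n=0$), and let $\mu$ be the median of $o,x,x'$. All $n$ hyperplanes separate $o$ from $\mu$. Choose $y$ on $\alpha$, between $o$ and $x$, with $d(y,\mu)\leq\delta$. A member of $\cW_i$ that $\alpha$ crosses between $y$ and $x$ separates $y$ from $\mu$, so there are at most $\delta$ of them. By (G1), $d(x,\mu)=O(\tau)$. The same holds for $x'$, so $d(x,x')=O(\tau)$.

If there is a next crossing, the two hyperplanes involved are at distance $O(\tau)$, which is less than $\rho$ for small $\eps$. They lie in one $\Gamma_0$-orbit, so they are equal. By induction the estimate holds at the last crossing, and the endpoints are within $\tau$ of that crossing.
\end{proof}

\subsection{Counting geodesics by repetition}
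Part (3) says that a word nearly determines the geodesic that carries it. So when we describe a geodesic one interval at a time, an interval whose letters we have already seen costs almost nothing.

\begin{dff}
A \emph{reading} of a short segment or short closed geodesic $\sigma$ is an ordered list $J_1,J_2,\dots$ of oriented intervals that partition its edges.
\begin{itemize}[leftmargin=0.2in]
\item[--] $J_n$ is a \emph{jump} if it does not start at an endpoint of an earlier interval.
\item[--] $J_n$ is \emph{free} if, for some index $i$ that is good for $\sigma$, every letter of $w_i(J_n)$ occurs in one of the words $w_i(J_m)$ with $m<n$.
\end{itemize}
We require that there be $O(\eps^{-7})$ intervals and $O(B)$ jumps, with implied constants fixed large enough for the two lemmas below. The \emph{cost} of the reading is the sum of $\ell(J_n)$ over the intervals that are not free.
\end{dff}

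\begin{prp}\label{prp_count}
For $0\leq\lambda=O(L)$, at most $e^{h\lambda+O(\eps L)}$ types contain a short segment or short closed geodesic with a reading of cost at most $\lambda$.
\end{prp}

\begin{proof}
For a closed geodesic, we may add a cut at the base point. We first record the positions, order and orientations of the intervals, which of them are free and for which index, and the numbers $\lceil\ell(J_n)\rceil$. There are polynomially many possibilities. We then determine, one interval at a time, the homotopy class of the projection of $J_n$ to $Y_0$.

The initial vertex is already known unless $J_n$ is a jump, in which case there are $e^{O(\rho)}$ choices. If $J_n$ is not free, there are then at most $e^{h\ell(J_n)+o(L)}$ choices for its class.

Suppose that $J_n$ is free for the index $i$. Apply Lemma \ref{lem_basic}(2), marking the endpoints of the paths $w_i(J_m)$ with $m\leq n$. These paths are reduced, so each is a concatenation of whole arcs. By Lemma \ref{lem_basic}(1), the number of terms in each concatenation is bounded. Every arc in $w_i(J_n)$ appears in an earlier word. Thus $w_i(J_n)$ is a product of a bounded number of subwords of earlier words and their inverses. This remains true after projecting to the alphabet $\Gamma_0\bs\cW_i$, in which the earlier words are known. So there are polynomially many choices for the projected word. By Lemma \ref{lem_basic}(3), each leaves $e^{O(\tau)}$ choices for the class.

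Finally, there are $P^k$ choices of initial sheet. The total is at most
\[
\exp\bigl(h\lambda+O(B\rho)+O(\eps^{-7}\tau)+\eps L+o(L)\bigr)=e^{h\lambda+O(\eps L)} .\qedhere
\]
\end{proof}

The reading with a single interval has cost at most $\ell(\sigma)$. The next two lemmas provide cheaper ones. A \emph{trimming} of a segment is an interval obtained by removing at most $\rho$ edges from each end.

\begin{lem}\label{lem_half}
Let $i$ be good for a short segment $\sigma$, and let $\sigma'$ be a trimming of $\sigma$. If no letter occurs exactly once in $w_i(\sigma')$, then $\sigma$ has a reading of cost at most $\frac12\ell(\sigma)+O(\eps L)$.
\end{lem}

\begin{proof}
If $w_i(\sigma')$ is empty, then $\sigma'$ is free. Otherwise, mark the endpoints of $w_i(\sigma')$ and cut its graph into $O(B)$ arcs. Cut $\sigma'$ into a bounded number of \emph{traversals}, that is, intervals whose word runs once through a single arc. Each arc has at least two traversals. First read, for each arc, the traversal with the smallest $\ell$. By \eqref{eq_add} this costs at most $\frac12\ell(\sigma)+o(L)$. The rest of $\sigma'$ consists of $O(B)$ intervals, all of which are free. In both cases the two ends of $\sigma$ cost $O(\rho)$.
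\end{proof}

Different indices may see different repetitions. The following lemma compares them.

\begin{lem}\label{lem_pairs}
Let $\gamma$ be a closed geodesic in $Y$ with $\ell(\gamma)\leq L$. Suppose that, for some good index $i_0$, no letter occurs exactly once in $w_{i_0}(\gamma)$. Then there is a bounded, possibly empty, collection of \emph{isolated pairs} $(I,I')$ of intervals in $\gamma$ with the following properties.
\begin{enumerate}[leftmargin=0.3in]
\item The intervals are pairwise edge-disjoint, and each has between $1$ and $\rho$ edges.
\item For every isolated pair and every good index $i$, some letter of $w_i(\gamma)$ occurs once in $I$, at most once in $I'$, and nowhere else.
\item Let $\kappa$ be the sum of $\ell(I)+\ell(I')$ over the isolated pairs. Then $\gamma$ has a reading of cost at most $\frac13L+\frac16\kappa+o(L)$.
\end{enumerate}
\end{lem}

\begin{proof}
Cut the graph of $w_{i_0}(\gamma)$ into $O(B)$ arcs, and cut $\gamma$ into traversals. Call an arc \emph{heavy} if it has at least three traversals, and let $U$ be the union of the traversals of heavy arcs. Every other arc has exactly two traversals. In particular, $U$ is a union of $O(B)$ intervals.

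Orient the two traversals of each non-heavy arc in the same direction along the arc, and cut them after corresponding $i_0$-edges. By (G1), we can do this so that corresponding pieces have between $\rho/2$ and $\rho$ edges together, except that the last two may have fewer, and so that each piece contains an $i_0$-edge. We obtain $O(\eps^{-4})$ pairs $(I_j,I_j')$ with $w_{i_0}(I_j)=w_{i_0}(I'_j)$. We number them arc by arc, in order along each arc, and name the two members so that $\ell(I_j)\leq\ell(I_j')$.

Declare the $j$-th pair isolated if, for every good $i$, some letter of $w_i(I_j)$ does not occur outside $I_j\cup I_j'$. Then (1) holds, and (2) follows from Lemma \ref{lem_basic}(1).

Suppose that the $j$-th pair is not isolated. Choose a good index $i$ for which every letter of $w_i(I_j)$ occurs outside $I_j\cup I_j'$. Let $U_j$ be the union of $U$ and all pairs numbered below $j$. It is a union of $O(B)$ intervals. Call a letter of $w_i(\gamma)$ \emph{early} if it occurs in $U_j$, and \emph{late} otherwise. A late letter of $w_i(I_j)$ must occur in a pair numbered above $j$. Apply Lemma \ref{lem_basic}(2), marking the endpoints of the paths given by the intervals of $U_j$. On each resulting arc, the letters are all early or all late. The path $w_i(I_j)$ repeats no edge, so it passes through marked vertices $O(B)$ times. We can therefore cut $I_j$ into $O(B)$ \emph{early} and \emph{late} pieces, according to their letters.

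We now describe two readings. Both begin with the traversal of smallest $\ell$ of each heavy arc, followed by the $O(B)$ remaining intervals of $U$, which are free. The first reading continues with the pairs in increasing order. The second continues with the pairs in decreasing order and with reversed orientations. In both, we read $I_j$ (piece by piece, if it has been cut) and then $I_j'$, which is free for the index $i_0$. After $U$, jumps occur only when a new arc is begun. So there are $O(B)$ jumps and $O(\eps^{-4}B)=O(\eps^{-7})$ intervals.

Early pieces are free in the first reading, and late pieces are free in the second. Consider the average of the two costs, up to a bounded error. A heavy arc contributes at most one third of the total $\ell$ of its traversals. An isolated pair contributes at most one half of $\ell(I_j)+\ell(I_j')$, and any other pair at most one quarter. By \eqref{eq_add}, the average is at most $\frac13(L-\kappa)+\frac12\kappa+o(L)$. This proves (3).
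\end{proof}

\subsection{Words in random matrices}
The first part of the next lemma is the estimate used in \cite{GHSSV}.

\begin{lem}\label{lem_matrices}
Let $q$ be an odd prime and let $w$ be a non-empty reduced word of length at most $n$. Substitute independent uniform elements of $\SL_2(\F_q)$ for its letters.
\begin{enumerate}[leftmargin=0.3in]
\item $\Prob(w=\pm1)=O(n/q)$.
\item If some letter occurs exactly once, then $w$ is uniformly distributed.
\item If $w=xuxv$, where $x$ does not occur in $u$ or $v$, then $\Prob(w=1)=O(n/q^2)$.
\item If $w=xux^{-1}v$, where $x$ does not occur in $u$ or $v$, then $\Prob(w=1\text{ and }u\neq\pm1)=O(1/q^2)$.
\end{enumerate}
\end{lem}

\begin{proof}
Outside an event of probability at most $n/q$, all the matrices have the form
\[
\begin{pmatrix}\xi&\eta\\ \zeta&(1+\eta\zeta)/\xi\end{pmatrix},\qquad \xi\neq0 .
\]
After clearing denominators, the condition that $w$ be scalar is given by polynomials of degree at most $2n$. They are not all zero, because this chart is Zariski dense and $\SL_2(\F_q(t))$ contains free groups of every finite rank. The Schwartz--Zippel lemma gives (1). Part (2) follows by conditioning on the other letters.

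In (3), the equation is $y^2=M$, where $y=xu$ and $M=v^{-1}u$. By Cayley--Hamilton, it implies $\tr(y)\,y=M+1$ and $\tr(y)^2=\tr(M)+2$. So it has at most two solutions $y$ if $M\neq-1$, and $O(q^2)$ solutions if $M=-1$. The event $M=-1$ is impossible if $v^{-1}u$ is freely trivial, and otherwise it has probability $O(n/q)$ by (1).

In (4), for given $u$ and $v$, the solutions $x$ form a coset of the centralizer of $u$ or the empty set. This centralizer has at most $2q$ elements when $u\neq\pm1$.
\end{proof}

%%%%%%%%%%%%%%%%%%%
\section{Construction of covers with large systole}

We can now compare the number of geodesics of each kind with the probability that they lift to closed paths in a random cover.

\begin{thm}\label{thm_main}
Let $\Gamma$ be an infinite hyperbolic group with a cubulated subgroup of finite index. Let $\Gamma$ act properly, cocompactly and isometrically on a proper geodesic space $Z$, with growth rate $h$. Then for every $\eta>0$ and all sufficiently large $L$ there is a subgroup $\Lambda\leq\Gamma$ such that
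\[
[\Gamma:\Lambda]\leq e^{(h+\eta)L}\qquad\text{and}\qquad\sys(\Lambda\bs Z)\geq L .
\]
\end{thm}

\begin{proof}
Passing to a finite index subgroup does not change $h$, so we may work in the setting of the previous sections. Let $K$ be a large constant, depending only on $\Gamma,X,Z,f$, and assume that $\eps\leq1/K$. The implied constants below do not depend on $K$. Put $T=(h+K\eps)L$ and choose a prime $q$ with $e^{T/(3k)}\leq q\leq2e^{T/(3k)}$. Then
\begin{equation}\label{eq_q}
q^{-(1-2\eps)k}\leq e^{-T/3+O(\eps L)} .
\end{equation}

Assign an independent uniform element of $\SL_2(\F_q)$ to each edge of each graph $G_i$. The boundary of a square in $Y$ carries freely trivial words. So we obtain a cover $\widehat Y\to Y$ with fiber $\SL_2(\F_q)^k$, in which a path $\sigma$ multiplies the $i$-th coordinate on the right by the value of $w_i(\sigma)$. The values for different indices $i$ are independent. The degree of $\widehat Y$ over $\Gamma\bs X$ is at most
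\begin{equation}\label{eq_degree}
e^{O(\rho)}P^kq^{3k}\leq e^{T+O(\eps L)} .
\end{equation}
Say that a closed geodesic $\gamma$ in $Y$ \emph{survives} if every $w_i(\gamma)$ has value $1$. We will show that, with probability tending to $1$, no $\gamma$ with $\ell(\gamma)\leq L$ survives.

First we control the exception in Lemma \ref{lem_matrices}(4).

\begin{clm}
There is a constant $K_1$, independent of $K$ and $\eps$, such that the following holds with probability tending to $1$. Let $\sigma$ be a short segment and let $D$ be a set of indices that are good for $\sigma$. Suppose that for each $i\in D$ there is a trimming $\sigma_i$ of $\sigma$ such that $w_i(\sigma_i)$ is non-empty and has value $\pm1$. Then
\[
|D|\log q\leq\tfrac12h\,\ell(\sigma)+K_1\eps L .
\]
\end{clm}

To prove this, fix $D$, the number $\lambda=\lceil\ell(\sigma)\rceil$, and the position of each subword $w_i(\sigma_i)$ in $w_i(\sigma)$. There are polynomially many choices. The subwords are then determined by the type of $\sigma$.

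Suppose first that each subword has a letter that occurs in it exactly once. There are at most $e^{h\lambda+O(\eps L)}$ types, and for each of them the subwords all have value $\pm1$ with probability at most $e^{o(L)}q^{-3|D|}$. Otherwise, Lemma \ref{lem_half} and Proposition \ref{prp_count} leave at most $e^{h\lambda/2+O(\eps L)}$ types, and the probability for each is at most $e^{o(L)}q^{-|D|}$. In both cases, if $K_1$ is large, the data that violate the inequality have total probability at most $e^{-\eps L}$. This proves the Claim.

Now choose one closed geodesic $\gamma$ in each type that contains a closed geodesic with $\ell\leq L$. Survival depends only on the type. We divide these geodesics into four classes, and bound the probability that the conclusion of the Claim holds and some member of the class survives. In each class we use only the good indices, of which there are at least $(1-2\eps)k$.

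\smallskip
\noindent\textbf{Case 1.} \emph{For every good $i$, some letter occurs exactly once in $w_i(\gamma)$.}
There are at most $e^{hL+O(\eps L)}$ types. By Lemma \ref{lem_matrices}(2) and \eqref{eq_q}, each survives with probability at most $e^{-T+O(\eps L)}$.

\smallskip
For every other $\gamma$, fix isolated pairs and the number $\kappa$ as in Lemma \ref{lem_pairs}. By \eqref{eq_add}, $\kappa\leq L+o(L)$.

\smallskip
\noindent\textbf{Case 2.} \emph{There are no isolated pairs.}
By Lemma \ref{lem_pairs}(3) and Proposition \ref{prp_count}, there are at most $e^{hL/3+O(\eps L)}$ types. By Lemma \ref{lem_matrices}(1), each survives with probability at most $e^{-T/3+O(\eps L)}$.

\smallskip
In the remaining cases, take an isolated pair. Its complement in $\gamma$ consists of two intervals, possibly without edges, and one of them has $\ell\leq L/2+O(1)$. If that interval contains both members of another isolated pair, pass to this new pair and to the subinterval between its members. Repeating this step, we arrive at an isolated pair $(I,I')$ and an interval $J$ joining its members, such that $\ell(J)\leq L/2+O(1)$ and $J$ does not contain both members of any isolated pair. Let $\sigma$ be the segment formed by $I$, $J$ and $I'$.

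For each good $i$, choose a letter $x_i$ for $(I,I')$ as in Lemma \ref{lem_pairs}(2). If $x_i$ occurs once, or twice with the same sign, then Lemma \ref{lem_matrices}(2) and (3) give
\begin{equation}\label{eq_two}
\Prob\bigl(w_i(\gamma)=1\bigr)\leq e^{o(L)}q^{-2}.
\end{equation}
Otherwise we call $i$ \emph{exceptional}. Up to a cyclic permutation we then have
\[
w_i(\gamma)=x_i^{\pm1}\,u_i\,x_i^{\mp1}\,v_i,
\]
where $u_i$ is the word of a trimming of $\sigma$ that contains $J$. The word $u_i$ is non-empty because $w_i(\gamma)$ is cyclically reduced.

\smallskip
\noindent\textbf{Case 3.} \emph{The interval $J$ contains one member of another isolated pair.}
The second member of that pair lies outside $\sigma$. Let $i$ be exceptional, and consider the letter that Lemma \ref{lem_pairs}(2) provides for that pair. It occurs exactly once in $w_i(\gamma)$, or else exactly once in $u_i$. In the second case $\Prob(u_i=\pm1)=O(q^{-3})$. By Lemma \ref{lem_matrices}(2) and (4), the bound \eqref{eq_two} therefore holds for all good indices. So each type survives with probability at most $e^{-2T/3+O(\eps L)}$. By Lemma \ref{lem_pairs}(3), there are at most $e^{hL/2+O(\eps L)}$ types.

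\smallskip
\noindent\textbf{Case 4.} \emph{The interval $J$ contains no member of an isolated pair.}
Then \eqref{eq_add} gives $\ell(J)\leq L-\kappa+o(L)$, and hence
\[
\ell(\sigma)\leq\beta+O(\eps L),\qquad\text{where }\beta=\min\{L/2,\,L-\kappa\}.
\]
Let $D$ be the set of exceptional indices for which $u_i$ has value $\pm1$. By the Claim, we need only consider sets $D$ with $|D|\log q\leq\frac12h\beta+O(\eps L)$. Fix one of them. We use Lemma \ref{lem_matrices}(1) for $i\in D$, Lemma \ref{lem_matrices}(4) for the other exceptional indices, and \eqref{eq_two} for the remaining good indices. The probability that $\gamma$ survives with this set $D$ is at most
\[
e^{o(L)}q^{-2(1-2\eps)k+|D|}\leq\exp\left(-\tfrac23T+\tfrac12h\beta+O(\eps L)\right).
\]
For each value of $\lceil\kappa\rceil$ there are at most $\exp\bigl(h(\frac13L+\frac16\kappa)+O(\eps L)\bigr)$ types. Moreover,
\[
\tfrac13L+\tfrac16\kappa+\tfrac12\min\{L/2,\,L-\kappa\}\leq\tfrac23L,
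\]
since the left-hand side is largest at $\kappa=L/2$. Summing over $D$, over the types and over $\lceil\kappa\rceil$, we obtain a total probability of at most $e^{2(hL-T)/3+O(\eps L)}$.

\smallskip
Each of the four cases contributes at most $e^{-K\eps L/3+O(\eps L)}$, which tends to $0$ if $K$ is large enough. Hence the matrices can be chosen so that $\widehat Y$ has no closed geodesic with $\ell\leq L$. Let $\Lambda$ be the fundamental group of a component of $\widehat Y$. By \eqref{eq_sys} and \eqref{eq_degree},
\[
\sys(\Lambda\bs Z)\geq L-A\qquad\text{and}\qquad[\Gamma:\Lambda]\leq e^{(h+K\eps+O(\eps))L}.
\]
The theorem follows by taking $\eps$ small in terms of $\eta$ and replacing $L$ by $L+A$.
\end{proof}

For manifolds, the theorem takes the following form.

\begin{cor}\label{cor_main}
Let $M$ be a closed Riemannian manifold of volume entropy $h>0$ whose fundamental group is hyperbolic and has a cubulated subgroup of finite index. Then there are finite covers $M_V\to M$, defined for all large $V$, such that
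\[
\lim_{V\to\infty}\frac{\vol(M_V)}{V}=1\qquad\text{and}\qquad
\liminf_{V\to\infty}\frac{\sys(M_V)}{\log\vol(M_V)}\geq\frac1h .
\]
This applies with $h=2$ to every closed hyperbolic $3$-manifold. It applies with $h=n-1$ to every closed hyperbolic $n$-manifold that is arithmetic of simplest type or commensurable with a reflection orbifold.
\end{cor}

\begin{proof}
Let $Z$ be the universal cover of $M$, and apply Theorem \ref{thm_main} with $L=(\log V)/(h+2\eta)$. This gives a cover $M'$ of systole at least $L$ and volume $o(V)$. By construction, $\pi_1(M')$ is a non-trivial finitely generated subgroup of a right-angled Artin group. It is therefore residually torsion-free nilpotent, and so it maps onto $\Z$. Let $M_V$ be a cyclic cover of $M'$ of degree $\lfloor V/\vol(M')\rfloor$. Passing to a cover does not decrease the systole, so the first statement follows by letting $\eta$ tend to $0$ slowly.

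Closed hyperbolic $3$-manifold groups are cubulated by Bergeron and Wise \cite{BW}, using the surfaces of Kahn and Markovic \cite{KM}. For arithmetic manifolds of simplest type see \cite{BHW,BW}, and for cocompact hyperbolic reflection groups see \cite{NR}.
\end{proof}

We end with a remark on the scope of Theorem \ref{thm_main}. Let $N(L)$ be the least index of a subgroup of systole at least $L$. Together with \eqref{eq_moore}, the theorem gives
\[
\frac h2\ \leq\ \liminf_{L\to\infty}\frac{\log N(L)}{L}\ \leq\ \limsup_{L\to\infty}\frac{\log N(L)}{L}\ \leq\ h .
\]
This holds, for instance, for every finitely presented $C'(1/6)$ group \cite{Wis}, with respect to the word metric of any finite generating set. The cube complex affects only the error terms. Some hypothesis beyond hyperbolicity appears to be necessary: $N(L)$ is finite for all $L$ only if $\Gamma$ is residually finite, and a hyperbolic group that is not residually finite has been announced in \cite{OAI}.

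%%%%%%%%%%%%%%%%%%%
\end{document}
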